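\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the three-dimensional hard-sphere Boltzmann equation forms
singularities in finite time in polynomially weighted spaces. For every
$5<k<6$ we find an open set of smooth data with tails of order $|v|^{-k}$
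for which the temperature diverges at every point like $(T-t)^{k-6}$, while
the distribution function and the mass density stay bounded. These data have
bounded energy density and infinite total energy. For other data, of finite
mass, energy and entropy, a local moment of any prescribed order in $(2,3)$
blows up. The mechanism is kinetic: fast particles multiply in the gas like
neutrons in a reactor, and the singularity occurs when a contracting cloud
becomes critical. Subcriticality is also the exact condition for local
solvability. Rapidly decaying data are not covered.
\end{abstract}

\title[Finite-time blow-up for hard spheres]{Finite-time blow-up for the
hard-sphere Boltzmann equation in polynomially weighted spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem setup and goal of this paper}

A dilute gas of identical elastic hard spheres in $\R^3$ is described by a
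distribution function $f(t,x,v)\ge0$ that solves the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf
=\frac1{4\pi}\int_{\R^3\times\Sp}|v-v_1|
\big(f(v^*)f(v_1^*)-f(v)f(v_1)\big)\,d\sigma\,dv_1 ,
\end{equation}
where
\[
v^*=\frac{v+v_1}2-\frac{|v-v_1|}2\sigma,\qquad
v_1^*=\frac{v+v_1}2+\frac{|v-v_1|}2\sigma .
\]
The densities of mass, momentum and energy, and the collision frequency, are
\[
(\rho_f,j_f,e_f)=\int_{\R^3}(1,v,|v|^2)f\,dv,\qquad
\nu_f(v)=\int_{\R^3}|v-v_1|f(v_1)\,dv_1 .
\]

Whether smooth solutions of \eqref{eq:B} with large data can become singular
is a basic question of kinetic theory. Ampatzoglou and L\'eger \cite{AL}
argue that the large-data problem is best posed in spaces with polynomial
weights in $v$. They prove moment-preserving bounds for the gain operator
with a view to well-posedness and propagation of moments in such spaces.

In this paper we study the evolution itself, for data that decay like
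$|v|^{-k}$ with $k>5$. This is the range in which the decay controls
$\rho_f$, $j_f$ and $e_f$, so that free transport alone cannot make them
unbounded. We find the exact condition for local solvability, and we show that
for $k<6$ solutions blow up in finite time in a stable way.

\subsubsection*{The bilinear gain operator and the function spaces}
Following \cite{AL}, we put the faster of the two starred velocities in the
second argument:
\[
Q^+(f,g):=\frac1{2\pi}\int_{\R^3\times\Sp}|v-v_1|f(v^*)g(v_1^*)
\mathbf 1_{|v_1^*|>|v^*|}\,d\sigma\,dv_1 .
\]
The right side of \eqref{eq:B} is then $Q^+(f,f)-f\nu_f$. Set
\[
X=(1+|x|^2)^{1/2},\qquad Z=(1+|x|^2+|v|^2)^{1/2}.
\]
Let $Y_k$ be the space of continuous functions on $\R^6$ with
$\|f\|:=\sup Z^k|f|<\infty$, and let $Y_k^\infty$ consist of the smooth
functions whose derivatives of all orders lie in $Y_k$. For a compact interval
$I$, let $\cY(I)$ be the space of continuous functions on $I\times\R^6$ that
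are bounded in $Y_k$. A \emph{solution} is a function that belongs to $\cY(I)$
for every compact subinterval $I$ of its time interval and satisfies
\eqref{eq:B} along the characteristics. For $k\le6$, the decay in $x$ is a
restriction on the data only, see Lemma \ref{lem:decay}.

\subsubsection*{Related literature}
Global weak solutions for large data are due to DiPerna and Lions \cite{DL}.
Global strong solutions are known near vacuum \cite{IS} and near travelling
Maxwellians of small mass \cite{BGGL}. For the homogeneous equation, the
propagation of pointwise polynomial bounds goes back to Carleman \cite{Car}
and Arkeryd \cite{Ar}. Polynomial tails near equilibrium are treated in
\cite{GMM,BG,Cao}. A key quantity in this theory is the asymptotic ratio
$4/(k-2)$ of gain to loss for the tail $|v|^{-k}$, which is below one when
$k>6$. In that range Zhu \cite{Zhu} recently obtained global bounds for large
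data in one space dimension. In three dimensions, Golding, Henderson and
Silvestre \cite{GHS} proved, for sufficiently large $k$, the a priori estimate
\begin{equation}\label{eq:GHS}
\|\la v\ra^kf(t)\|_{L^\infty}\le\|\la v\ra^kf_0\|_{L^\infty}
\exp\Big(C\int_0^t\|\la v\ra^4f\|_{L^\infty}\,dt'\Big).
\end{equation}

In the negative direction, the equation without its loss term blows up
\cite{ACI}. For the full hard-sphere equation there are ill-posedness
\cite{CGSZ} and non-uniqueness \cite{OAI} results at low regularity, and
homogeneous solutions whose energy increases \cite{LW}. Singularities from
smooth data were constructed for the Landau equation by Bedrossian, Chen,
Gualdani, Ji, Vicol and Yang \cite{BCG}, for the cut-off Boltzmann equation by
Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ}, and without cut-off in
\cite{NC}. These solutions follow an implosion of the Euler equations. The
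method allows Gaussian tails, but it needs a kernel $|v-v_1|^\gamma$ with
$\gamma>\sqrt3$. By \cite{GHS}, the known implosions cannot be used in this
way for hard spheres, where $\gamma=1$, and the possibility of a kinetic
mechanism is left open there.

We exhibit a kinetic mechanism, for heavy tails. Two of its ingredients are
classical. The linear equation for fast particles in a medium at rest comes
from the theory of collision cascades \cite{Sig,Cor}. The criticality
eigenvalue, and the formula for its variation in terms of the adjoint
eigenfunction, come from neutron transport \cite{CZ,MK}.

\subsection{Heuristics}

\subsubsection*{The cascade}
A very fast particle sees the gas as a frozen medium of density $\rho(x)$.
Each collision replaces it with two slower particles. Since the mean free
path of a hard sphere does not depend on its speed, this process preserves
power laws. A tail $|v|^{-k}u(x,\widehat v)$ should satisfy
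\begin{equation}\label{eq:onespeed}
\omega\cdot\nabla_xu+\rho u=\rho\,\cK_ku,\qquad
\cK_ku(\omega):=\frac2\pi\int_{\Sp}(\omega\cdot\omega')_+^{k-3}
u(\omega')\,d\omega' .
\end{equation}
This is a one-speed transport equation with $\cK_k1=4/(k-2)$ secondaries per
collision. Define $P_{k,\rho}:=\cT_\rho\cK_k$, where
\[
\cT_\rho u(x,\omega):=\int_0^\infty e^{-\int_0^s\rho(x-s'\omega)\,ds'}
\rho(x-s\omega)\,u(x-s\omega,\omega)\,ds .
\]
Let $\lambda_k(\rho)$ be the spectral radius of $P_{k,\rho}$ on
$C_b(\R^3\times\Sp)$. If the tail arrives from far away with amplitude $\eps$,
then $u=\eps\sum_nP_{k,\rho}^n1$. We call $\rho$ \emph{subcritical} if
$\lambda_k(\rho)<1$, in which case the series converges. If $d$ is the
supremum of the integrals of $\rho\ge0$ over lines, then
\begin{equation}\label{eq:lambdabound}
\lambda_k(\rho)\le\|P_{k,\rho}\|\le\frac4{k-2}\,(1-e^{-d}).
\end{equation}
Thus every cloud with $d<\infty$ is subcritical when $k\ge6$. When $k<6$, thin
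clouds are subcritical and thick ones are not.

\subsubsection*{Reaching criticality}
A contracting cloud becomes thicker. Suppose that $\lambda_k$ reaches $1$ at
time $T$, with $\tau:=1-\lambda_k\approx T-t$. The medium looks frozen at
speeds $|v|\gtrsim1/\tau$, and there the tail has amplitude $\eps/\tau$. These
particles carry the energy density $\eps\tau^{k-6}$ and the momentum density
$\eps\tau^{k-5}$. For $5<k<6$ the first diverges while the second tends to
zero. The gas therefore becomes infinitely hot before the heating can stop
the contraction.

\subsection{Main results}

The first theorem describes the local theory.

\begin{theorem}\label{thm:local}
Let $k>5$ and $0\le f_0\in Y_k$.
\begin{enumerate}
\item[(i)] Suppose $\lambda_k(\rho_{f_0})<1$, which always holds if $k\ge6$.
Then there are $T\in(0,\infty]$ and a unique solution $f$ on $[0,T)$ with
datum $f_0$. It is non-negative and subcritical, and if $T<\infty$ then
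\[
\limsup_{t\to T}\|f(t)\|=\infty\qquad\text{or}\qquad
\lim_{t\to T}\lambda_k(\rho_f(t))=1 .
\]
For $t_1<T$, the solution map is analytic from a neighborhood of $f_0$ in
$Y_k$ to $\cY([0,t_1])$. If $f_0\in Y_k^\infty$, all derivatives of $f$ in
$(x,v)$ lie in $\cY([0,t_1])$, so that $f$ is a classical solution.
\item[(ii)] If $\lambda_k(\rho_{f_0})\ge1$ and $\inf Z^kf_0>0$, there is no
non-negative solution with datum $f_0$ on any interval $[0,t_1]$, $t_1>0$.
\end{enumerate}
\end{theorem}

For $K>0$, consider the exact solution
\[
M(t,x,v)=K\pi^{-3/2}\exp\big(-|v|^2-|x+(1-t)v|^2\big),
\]
which contracts until $t=1$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $5<k<6$. There is $K_c=K_c(k)>0$ such that the following holds for
$K_c<K<2K_c$ and all sufficiently small $\eps>0$. Let $0\le f_0\in Y_k^\infty$
satisfy
\begin{equation}\label{eq:small}
\|f_0-M(0)\|+\|\nabla_x(f_0-M(0))\|\le\eps .
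\end{equation}
Then $f_0$ is subcritical, and the time $T$ of Theorem \ref{thm:local} is
$T=1-\sqrt{K/K_c-1}+O(\eps)$. On $[0,T)$ we have
\begin{equation}\label{eq:upper}
1-\lambda_k(\rho_f(t))\approx T-t,\qquad
|f-M|\lesssim\frac{\eps Z^{-k}}{T-t+X/Z}.
\end{equation}
Suppose in addition that, for some $\eps_0>0$,
\begin{equation}\label{eq:tail}
f_0\ge\eps_0Z^{-k}\qquad\text{whenever }|x\times v|\le|v|^{5/4}.
\end{equation}
Then $f$ blows up at time $T$. As $t\to T$, locally uniformly in $x\in\R^3$,
\begin{equation}\label{eq:rates}
\begin{gathered}
\frac{\eps_0}{T-t}\lesssim\|\la v\ra^kf(t)\|_{L^\infty_{x,v}}
\lesssim\frac{\eps}{T-t},\\
\frac{\eps_0X^{3-k}}{(T-t)^{6-k}}\lesssim e_f(t,x)
\lesssim\frac{\eps}{(T-t)^{6-k}} .
\end{gathered}
\end{equation}
The implicit constants depend only on $k$ and $K$.
\end{theorem}

\begin{remark}
The theorem applies to the real-analytic datum
\[
f_0=K\pi^{-3/2}e^{-|v|^2-|x+v|^2}+\eps(1+|x|^2+|v|^2)^{-k/2}
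\]
with $\eps$ small, and to all data in $Y_k^\infty$ close to it in the norm of
\eqref{eq:small}. Multiplying the last term by $\exp(-|x\times v|^2/Z^{5/2})$
gives an example of finite mass. By \eqref{eq:upper}, the quantities
$\la v\ra^{k-1}f$, $\rho_f$, $j_f$, $\nu_f/\la v\ra$ and $\int f|\log f|\,dv$
stay bounded up to time $T$. We will also see that $f\gtrsim f_0(x-tv,v)$, so
$\rho_f$ is locally bounded below. Hence the temperature diverges at every
point. It also follows that \eqref{eq:GHS} fails for $5<k<6$.
\end{remark}

Data satisfying \eqref{eq:tail} have bounded energy density, but infinite total
energy. With finite total energy, blow-up still occurs in the spaces
$\la v\ra^{-m}L^p_v$ of \cite{AL}.

\begin{theorem}\label{thm:finite}
Let $1\le p\le\infty$ and $5<k:=m+3/p<6$. There is a positive subcritical
datum $f_0\in Y_k^\infty$ with
\[
\int_{\R^6}(1+|x|^2+|v|^2+|\log f_0|)f_0\,dx\,dv<\infty,\qquad
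\big\|\la v\ra^m\sup_xf_0\big\|_{L^p_v}<\infty,
\]
for which $T<\infty$ and, for every $x\in\R^3$,
\[
\liminf_{t\to T}\,|\log(T-t)|^{-1/2}\,
\|\la v\ra^mf(t,x,\cdot)\|_{L^p_v}>0 .
\]
\end{theorem}

\begin{remark}
Equation \eqref{eq:B} is invariant under $f\mapsto a^{-1}f(t/a,x/a,v)$. Taking
$a$ large, we obtain blow-up from data that are arbitrarily small in
$\la v\ra^{-m}L^p_vL^\infty_x$. Free transport preserves the norm of this
space, so the growth is caused by collisions.
\end{remark}

\begin{remark}
We do not prove blow-up for Gaussian or Schwartz data, and that problem
remains open. By \eqref{eq:lambdabound}, our mechanism is absent for $k\ge6$.
It also uses the whole space, since the fast particles travel through a near
vacuum before they reach the cloud.
\end{remark}

\subsection*{Organization of the paper}
\begin{itemize}
\item[--] Section \ref{sec:tools} compares the gain operator, integrated along
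characteristics, with $P_{k,\rho}$.
\item[--] Section \ref{sec:onespeed} studies the eigenvalue $\lambda_k$ and
defines $K_c$.
\item[--] Section \ref{sec:local} proves Theorem \ref{thm:local}.
\item[--] Section \ref{sec:blowup} follows the solution up to criticality and
proves Theorems \ref{thm:main} and \ref{thm:finite}.
\end{itemize}

\subsection*{Notation}
Throughout, $k>5$ and
\[
q=X/Z,\qquad R=ZX^{3-k},\qquad \alpha=\tfrac14\min(k-5,1),\qquad
\beta=1+3\alpha<k-4 .
\]
\begin{itemize}
\item We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for a two-sided
bound. Constants may depend on $k$ and on an upper bound for the time.
\item We set $\la v\ra=(1+|v|^2)^{1/2}$ and $\widehat v=v/|v|$, with any fixed
choice of $\widehat 0$. A function of $\omega\in\Sp$ is regarded as a function
of $v$ through $\omega=\widehat v$.
\item We use the weaker norm $\|f\|_*=\sup qZ^k|f|$. For functions of time,
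$\|\cdot\|$ and $\|\cdot\|_*$ include the supremum in time.
\item $E$ is the space of continuous functions on $\R^3$ with
$\|\rho\|_E=\sup X^\beta|\rho|<\infty$.
\item The index $k$ is often dropped from $\cK_k$, $P_{k,\rho}$ and
$\lambda_k$.
\end{itemize}

\section{Technical toolbox}\label{sec:tools}

We will often use the following elementary facts. For bounded $s$ we have
$Z(x-sv,v)\approx Z$, and
\begin{equation}\label{eq:char}
|v\cdot\nabla_xq|\le2,\qquad qR\le1,\qquad
\int_0^s(RX^\alpha)(x-s'v,v)\,ds'\lesssim1 .
\end{equation}
The last bound holds because $Z\le|v|+X$ and $k-3-\alpha>1$. It expresses that
a particle of any speed meets a bounded amount of gas.

\subsection{Weighted bounds}
Let $\Pi(v,w)$ be the plane through $v$ orthogonal to $v-w$. Carleman's
representation \cite{Car} reads
\begin{equation}\label{eq:carleman}
Q^+(f,g)(v)=\frac2\pi\int_{\R^3}\frac{f(w)}{|v-w|}
\int_{\Pi(v,w)}g(w_1)\mathbf 1_{|w_1|>|w|}\,dw_1\,dw .
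\end{equation}
By conservation of energy $|w|^2+|w_1|^2\ge|v|^2$, so $|w_1|\ge|v|/\sqrt2$ in
\eqref{eq:carleman}.

\begin{lemma}\label{lem:bounds}
\textup{(a)} If $|f|\le q^{-2}Z^{-k}$ and $3\le\kappa\le k+1$, then
\[
\rho_{|f|}\lesssim X^{3-k},\qquad Q^+(|f|,Z^{-\kappa})\lesssim RZ^{-\kappa}.
\]
Moreover, for $i=1,2$, uniformly in the constants $\tau,\mu>0$,
\begin{equation}\label{eq:Dbound}
Q^+\big(|f|,Z^{-k}(\tau+\mu q)^{-i}\big)\lesssim RZ^{-k}(\tau+\mu q)^{-i}.
\end{equation}
\textup{(b)} If $|f|\le q^{-1-\alpha}Z^{-k}$, then
$\int|v||f|\,dv\lesssim X^{4-k}=Rq$. Hence
$\big|\nu_f-|v|\rho_f\big|\lesssim Rq$ and $|\nu_f|\lesssim R$.
\end{lemma}

\begin{proof}
The moment bounds follow by rescaling $v$ by $X$. For $g=Z^{-\kappa}$, the
plane integral in \eqref{eq:carleman} is
$\lesssim\int_{\Pi}(Z^2+|w_1|^2)^{-\kappa/2}dw_1\lesssim Z^{2-\kappa}$. Since
$k-2>3$,
\[
\int\frac{|f(w)|}{|v-w|}\,dw\le X^{-2}\int\frac{Z(x,w)^{2-k}}{|v-w|}\,dw
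\lesssim\frac{X^{3-k}}Z .
\]
The product of these bounds is $RZ^{-\kappa}$. Finally, $Z(x,w_1)\gtrsim Z$
gives
\[
\tau+\mu q\lesssim\frac{Z(x,w_1)}Z\,\big(\tau+\mu q(x,w_1)\big),
\]
so \eqref{eq:Dbound} follows from the case $\kappa=k-i$.
\end{proof}

By dominated convergence, $Q^+(f,g)$ and $\nu_f$ are continuous when
$f,g\in\cY(I)$, and $t\mapsto\rho_f(t)$ is continuous in $E$.

\subsection{Fast particles in a frozen gas}

\begin{lemma}\label{lem:cold}
Let $\|f\|_*\le1$, $|\kappa-k|\le\alpha$, and let $u$ be a function on $\Sp$
with $|u|\le1$. Then
\[
\big|Q^+(f,Z^{-\kappa}u)-\rho_f|v|Z^{-\kappa}\cK_\kappa u\big|
\lesssim RqZ^{-\kappa}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bounds} we may assume $q\le1/10$, so that $|v|\approx Z$. If
$|w|\ge|v|/10$, then $|f(w)|\lesssim q\cdot(q^{-2}Z^{-k})(x,w)$. By Lemma
\ref{lem:bounds}(a), such $w$ contribute $O(RqZ^{-\kappa})$ to both terms.

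Let $|w|<|v|/10$. The plane $\Pi(v,w)$ has unit normal $n=\widehat{v-w}$ and
distance $d=v\cdot n>|v|/2$ from the origin. On it the indicator in
\eqref{eq:carleman} equals $1$, and
$Z(x,w_1)^{-\kappa}=|w_1|^{-\kappa}(1+O(q^2))$. Radial projection onto the
sphere gives
\begin{equation}\label{eq:plane}
\frac2\pi\int_{\Pi(v,w)}|w_1|^{-\kappa}u(\widehat{w_1})\,dw_1
=d^{2-\kappa}\,\cK_\kappa u(n).
\end{equation}
The kernel of $\cK_\kappa$ is Lipschitz, and
\[
|n-\widehat v|+\big|d/|v|-1\big|+\big||v-w|/|v|-1\big|\lesssim|w|/|v|.
\]
So the factor multiplying $f(w)$ in \eqref{eq:carleman} is
$|v|Z^{-\kappa}\big(\cK_\kappa u(\widehat v)+O(q^2+|w|/|v|)\big)$. Integrate
in $w$ and use Lemma \ref{lem:bounds}.
\end{proof}

For $f\ge0$ and an initial time $t_0$, define the positive operator
\[
\cL_fh(t,x,v)=\int_{t_0}^te^{-\int_{t'}^t\nu_f(t'',x-(t-t'')v,v)\,dt''}
\,Q^+(f,h)(t',x-(t-t')v,v)\,dt' .
\]

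\begin{lemma}\label{lem:compare}
Let $t-t_0\le1$, $|\kappa-k|\le\alpha$, $L\ge1$ and $\delta\ge0$. Let
$0\le f\in\cY([t_0,t])$ and $0\le\bar\rho\in E$ satisfy
$\|f\|_*+\|\bar\rho\|_E\le N$. Let $u(t',x,\omega)$ be continuous, with
$0\le u\le NX^\alpha$ and
\[
\|\rho_f(t')-\bar\rho\|_E+\|u(t')-u(t)\|_{L^\infty}\le\delta+L(t-t')^\alpha,
\qquad t_0\le t'\le t .
\]
Then
\[
Z^\kappa\cL_f(Z^{-\kappa}u)(t)-P_{\kappa,\bar\rho}\,u(t)
\le C_N(\delta+Lq^\alpha).
\]
If $u(t_0)=0$, the same bound holds for the absolute value of the left side.
\end{lemma}

\begin{proof}
Both terms on the left are bounded, by Lemma \ref{lem:bounds} and
\eqref{eq:char}. So we may assume $q\le1/10$. Write $\omega=\widehat v$,
$s=|v|(t-t')$, $y=x-s\omega$ and $\delta'=\delta+Lq^\alpha$. Since
$s\le X+\la y\ra$, we have
\[
(t-t')+q(y,v)+\Big|\frac{Z(y,v)}Z-1\Big|\lesssim\min(1,q\la y\ra)
\le(q\la y\ra)^\alpha .
\]
Recall that $\beta-2\alpha=1+\alpha$. Lemmas \ref{lem:bounds}(b) and
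\ref{lem:cold} now give
\begin{align*}
|v|^{-1}\nu_f(t',y,v)&=\bar\rho(y)+O\big(\delta'\la y\ra^{-1-\alpha}\big),\\
|v|^{-1}Z^\kappa Q^+(f,Z^{-\kappa}u)(t',y,v)
&=\bar\rho(y)\,\cK_\kappa u(t,y,\omega)
+O\big(\delta'\la y\ra^{-1-\alpha}\big).
\end{align*}
The errors are integrable in $s$, as are $\bar\rho$ and
$\bar\rho\,\cK_\kappa u$. Since $dt'=ds/|v|$, the quantity
$Z^\kappa\cL_f(Z^{-\kappa}u)$ differs by $O(\delta')$ from the part
$s\le|v|(t-t_0)$ of the integral defining $P_{\kappa,\bar\rho}u(t)$. The
remaining part is non-negative. If $u(t_0)=0$, it is $O(\delta')$, because on
it
\[
u(t)\le\delta+L(t-t_0)^\alpha\le\delta+L(s/|v|)^\alpha
\lesssim\delta'\la y\ra^\alpha.\qedhere
\]
\end{proof}

\subsection{Propagation of spatial decay}
The next lemma extends our uniqueness and non-existence statements to
non-negative solutions that are only assumed to be continuous and bounded in
$\la v\ra^{-k}L^\infty_{x,v}$.

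\begin{lemma}\label{lem:decay}
Let $5<k\le6$. Let $f$ be continuous on $[0,t_1]\times\R^6$, satisfy
\eqref{eq:B} along the characteristics, and obey
$0\le f\lesssim\la v\ra^{-k}$. If $f(0)\in Y_k$, then $f\in\cY([0,t_1])$.
\end{lemma}

\begin{proof}
Where $q\le1/2$ we already have $f\lesssim Z^{-k}$. From any other point,
follow the characteristic backwards until $q=1/2$ or $t=0$. This gives
\begin{equation}\label{eq:decay}
f(t,x,v)\lesssim Z^{-k}+\int_0^t\sup_{\la y\ra\approx Z}
Q^+(f,f)(t',y,v)\,dt' .
\end{equation}
For $\delta>0$, let $n(t)<\infty$ be the best constant in
$f(t)\le n(t)\la v\ra^{2-k}(Z^{-2}+\delta)$. In \eqref{eq:carleman}, use this
bound at $w$ and the bound $f\lesssim\la v\ra^{-k}$ at $w_1$. We get
$Q^+(f,f)\lesssim n(t)(X^{-2}+\delta)\la v\ra^{2-k}$. By \eqref{eq:decay} and
Gronwall's lemma, $n\lesssim1$ uniformly in $\delta$. Thus
$f\lesssim\la v\ra^{2-k}Z^{-2}$.

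Using the new bound at both $w$ and $w_1$, we find
$Q^+(f,f)\lesssim X^{-4}\la v\ra^{3-k}$, and so
$f\lesssim Z^{-k}+\la v\ra^{3-k}Z^{-4}$. Each of the two integrals in
\eqref{eq:carleman} is now $\lesssim X^{2-k}+X^{-4}\lesssim X^{2-k}$. Hence
$Q^+(f,f)\lesssim X^{-k}$, and \eqref{eq:decay} gives the claim.
\end{proof}

\section{The one-speed problem}\label{sec:onespeed}

In this section we show that a Gaussian cloud crosses criticality
transversally. We also show that the rate of change of $\lambda$ can be
controlled by the momentum density, without differentiating the latter.

\subsection{The principal eigenvalue}
We use the following form of the Krein--Rutman theorem, see
\cite[Ch.~V, \S5]{Sch} and \cite{dP}. Suppose that a compact operator on
$C_0(\R^3\times\Sp)$ maps every non-zero non-negative function to a strictly
positive one. Then its spectral radius is a positive, algebraically simple
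eigenvalue, with a strictly positive eigenfunction and a positive
eigenmeasure. It is the only point of the spectrum of maximal modulus.

\begin{lemma}\label{lem:KR}
The operator $P_{\kappa,\rho}$ is analytic in $\rho\in E$ and Lipschitz in
$\kappa>4$, and $\lambda_\kappa(\rho)$ is continuous in $(\kappa,\rho)$. If
$\rho>0$, then $\lambda_\kappa(\rho)$ is a positive, algebraically simple
eigenvalue with a strictly positive eigenfunction. In this case the rest of
the spectrum lies in a smaller disk, and $\lambda_\kappa(\rho)$ is strictly
decreasing in $\kappa$.
\end{lemma}

\begin{proof}
The regularity of $P_{\kappa,\rho}$ is clear, since the line integrals of
$|\rho|$ are $\lesssim\|\rho\|_E$. In the variable $y=x-s\omega'$, the operator
$\cK_\kappa\cT_\rho\cK_\kappa$ is an integral operator. Its kernel is
continuous for $x\ne y$ and bounded by $C|x-y|^{-2}\la y\ra^{-\beta}$. As an
$L^1$-valued function of $(x,\omega)$, the kernel is therefore continuous and
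vanishes at infinity. So this operator is compact, and hence so are
$P_{\kappa,\rho}^2$ and $\cA_\kappa^2$, where $\cA_\kappa=\cK_\kappa\cT_\rho$.
The non-zero spectrum thus consists of isolated eigenvalues, which implies the
continuity of $\lambda_\kappa$ \cite{Ka}. Also $\cA_\kappa$ maps $C_b$ into
$C_0$, so its non-zero spectrum on $C_0$ is that of $P_{\kappa,\rho}$, with
the same multiplicities.

Let $\rho>0$, and let $u\ge0$ be positive at $(y,\omega')$. Then
$\cA_\kappa u(y+s\omega',\omega)>0$ whenever $s\ge0$ and
$\omega\cdot\omega'>0$. Three steps reach every direction at $y$, a fourth
reaches any given position, and three more reach every direction there. So
$\cA_\kappa^7u>0$. The Krein--Rutman theorem applies to $\cA_\kappa^7$, and its
conclusions pass to the positive operator $\cA_\kappa$.

Finally, let $\kappa'>\kappa$ and let $u>0$ be the principal eigenfunction of
$\cA_{\kappa'}$. Then $\cA_\kappa u>\lambda_{\kappa'}u$ pointwise. Integrating
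against the eigenmeasure of $\cA_\kappa$ gives
$\lambda_\kappa>\lambda_{\kappa'}$.
\end{proof}

This proof works for any exponent $\beta>1$ in the definition of $E$. Note
also that $\lambda_\kappa$ is invariant under translations of $\rho$ and under
$\rho\mapsto a^{-1}\rho(\cdot/a)$.

\subsection{Variation of the eigenvalue}\label{sub:variation}
For the rest of this section, $5<k<6$. Let $0<\rho_*\in E$. By perturbation
theory \cite{Ka}, there is a ball $U\subset E$ around $\rho_*$ on which
$\lambda(\rho)$ remains a simple dominant eigenvalue. On $U$, both $\lambda$
and the eigenfunction
\[
\varphi_\rho:=\lim_{n\to\infty}\lambda(\rho)^{-n}P_\rho^n1\in C_b
\]
are analytic, bounded and Lipschitz in $\rho$. Moreover $\varphi_{\rho_*}>0$,
and $\varphi_\rho\ge0$ if $\rho\ge0$. Write
$\varphi^*(x,\omega)=\varphi(x,-\omega)$. For $\varphi=\varphi_\rho$, set
\[
W_\rho(x)=\lambda^2\Big(\iint\rho\,\varphi^*\cK\varphi\Big)^{-1}
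\int_{\Sp}\varphi^*(\lambda^{-1}\cK-1)\varphi\,d\omega .
\]

\begin{lemma}\label{lem:variation}
Let $U$ be small enough. Let $\rho(t)\ge0$ be a $C^1$ curve in $U$ with
$\rho+|\nabla\rho|\le NX^{3-k}$, such that $X^{k-4}\partial_t\rho$ is bounded
locally in time. Then
\[
\frac d{dt}\lambda(\rho)=\int W_\rho\,\partial_t\rho\,dx,\qquad
|W_\rho|+|\nabla W_\rho|\le C_NX^{8-2k},
\]
and $\varphi_\rho\le C_N\la x\times\omega\ra^{-1}$.
\end{lemma}

\begin{proof}
The map $\rho\mapsto\varphi_\rho$ is Lipschitz and commutes with translations,
and $\|\rho(\cdot+y)-\rho\|_E\lesssim|y|$ for small $y$. Hence $\varphi$ is
Lipschitz in $x$. The equation $\varphi=\lambda^{-1}\cT_\rho\cK\varphi$ then
gives
\[
\varphi+|\nabla_x\varphi|\lesssim I(x,\omega)
:=\int_0^\infty\la x-s\omega\ra^{3-k}\,ds
\lesssim\la x\times\omega\ra^{4-k}.
\]
Since $1<k-4<2$, this proves the bound on $\varphi$, and it gives
$\int I\,d\omega\lesssim X^{4-k}$. Also $I\lesssim X^{4-k}$ when
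$x\cdot\omega\le0$, so $\min(I,I^*)\lesssim X^{4-k}$. The normalizing integral
in $W_\rho$ is bounded below if $U$ is small. The bounds on $W_\rho$ and
$\nabla W_\rho$ follow.

The operator $\cK$ is symmetric and commutes with $\omega\mapsto-\omega$. Thus
\[
\omega\cdot\nabla_x\varphi=\rho(\lambda^{-1}\cK-1)\varphi,\qquad
-\omega\cdot\nabla_x\varphi^*=\rho(\lambda^{-1}\cK-1)\varphi^* .
\]
On each line, $\varphi$ vanishes at one end and $\varphi^*$ at the other. For
two times $t_1,t_2$, integrating
$\omega\cdot\nabla_x(\varphi_1\varphi_2^*)$ therefore yields
\[
\iint\varphi_2^*\Big[\rho_1(\lambda_1^{-1}\cK-1)
-\rho_2(\lambda_2^{-1}\cK-1)\Big]\varphi_1\,d\omega\,dx=0 .
\]
Divide by $t_1-t_2$ and let $t_2\to t_1$. Dominated convergence applies
because $X^{4-k}X^{8-2k}$ is integrable for $k>5$.
\end{proof}

\subsection{The critical Gaussian cloud}
Let $G(x)=e^{-|x|^2}$ and $\ell(K)=\lambda(KG)$ for $K>0$.

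\begin{proposition}\label{prop:Kc}
There is $K_c>0$ such that $\ell<1$ on $(0,K_c)$, $\ell(K_c)=1$ and
$\ell'(K_c)>0$.
\end{proposition}

\begin{proof}
By the Funk--Hecke formula, $\cK$ acts on the spherical harmonics of degree
$n$ as multiplication by $\mu_n=4\int_0^1r^{k-3}p_n(r)\,dr$, where $p_n$ is
the Legendre polynomial. Thus
\[
\mu_0=\frac4{k-2}>1,\qquad \mu_1=\frac4{k-1}<1,\qquad
|\mu_n|\le\frac4{\sqrt{(2k-5)(2n+1)}}<1\quad(n\ge3),
\]
the last by the Cauchy--Schwarz inequality. By \eqref{eq:lambdabound},
$\ell(K)\to0$ as $K\to0$. It suffices to show that $\ell>1$ for large $K$, and
that $\ell'>0$ wherever $\ell=1$. Let $\rho=KG$ and $\varphi=\varphi_\rho>0$.

\smallskip
\noindent\textbf{Thick clouds.} Let $u=\log\varphi$, so that
$\omega\cdot\nabla_xu+\rho=\ell^{-1}\rho\,\cK\varphi/\varphi$. Denote the kernel
of $\cK$ by $\cK(\omega,\omega')$, and set
\[
\mathcal E(x)=\iint\cK(\omega,\omega')\big(u(\omega)-u(\omega')\big)^2
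\,d\omega\,d\omega' .
\]
The symmetry of the kernel and the inequality $\cosh r\ge1+r^2/2$ give
\[
\int\frac{\cK\varphi}\varphi\,d\omega\ge4\pi\mu_0+\frac{\mathcal E}2.
\]
Moreover,
\[
(\mu_0-\mu_1)\int\omega u\,d\omega
=\iint\cK(\omega,\omega')\,\omega\,\big(u(\omega)-u(\omega')\big)
\,d\omega\,d\omega'=O(\mathcal E^{1/2}).
\]
Test the equation for $u$ against $\chi(x)^2$, where $\chi\in C_c^\infty$ is
fixed and non-zero. We obtain
\[
\ell^{-1}\int\chi^2\rho\Big(4\pi\mu_0+\frac{\mathcal E}2\Big)
\le4\pi\int\chi^2\rho+C\int|\chi||\nabla\chi|\,\mathcal E^{1/2}.
\]
The last term is at most
$\frac1{2\ell}\int\chi^2\rho\,\mathcal E+C\ell\int|\nabla\chi|^2/\rho$. Since
$\ell\le\mu_0$, we conclude that $\mu_0/\ell\le1+CK^{-2}$. So $\ell>1$ for
large $K$.

\smallskip
\noindent\textbf{Transversality.} Suppose $\ell(K)=1$. Let $\varphi_\pm$ be the
even and odd parts of $\varphi$ in $\omega$, and let
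$I_\pm=\iint\rho\,\varphi_\pm(\cK-1)\varphi_\pm$. By Lemma
\ref{lem:variation}, $\ell'(K)$ is a positive multiple of $I_+-I_-$. We have
$I_-\le0$, since $\mu_n<1$ for odd $n$. We also have
\[
I_++I_-=\iint\varphi\,\omega\cdot\nabla_x\varphi>0,
\]
since $\varphi$ goes from $0$ to a positive limit along every line. Hence
$I_+-I_->0$.
\end{proof}

\section{Subcritical data}\label{sec:local}

Here the initial time is $t_0=0$. Let $S_th(x,v)=h(x-tv,v)$ and
\[
\cB(f,g)(t)=\int_0^tS_{t-t'}\big(Q^+(f,g)-g\nu_f\big)(t')\,dt' .
\]
The equation becomes $f=S_tf_0+\cB(f,f)$. Along a characteristic,
\eqref{eq:char} gives $q(t)R(t')\le1+2(t-t')R(t')$, and so
\begin{equation}\label{eq:qR}
q(t)\int_0^tR(t')\,dt'\lesssim t .
\end{equation}
By Lemma \ref{lem:bounds}, on $\cY([0,t_1])$ we therefore have
\begin{equation}\label{eq:bilinear}
\|\cB(f,g)\|\lesssim\|f\|_*\|g\|,\qquad
\|\cB(f,g)\|_*\lesssim t_1\|f\|_*\|g\| .
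\end{equation}
The first estimate loses no moments, but its constant does not become small
with $t_1$. Subcriticality takes the place of this smallness.

\subsection{The linear problem}

\begin{proposition}\label{prop:linear}
Let $0\le\rho_0\in E$ be subcritical and let $N>0$. There are $\delta,C>0$ with
the following property. If $t_1\le\delta$, and $0\le f\in\cY([0,t_1])$
satisfies $\|f\|_*\le N$ and $\|\rho_f(t)-\rho_0\|_E\le\delta$ for all $t$, then
$\cG_f:=(1-\cB(f,\cdot))^{-1}$ exists on $\cY([0,t_1])$ and has norm at most
$C$. Moreover $\cG_fS_tf_0\ge0$ if $f_0\ge0$.
\end{proposition}

\begin{proof}
Let $u=(1-P_{\rho_0})^{-1}1$, so that $1\le u\lesssim1$. Lemma
\ref{lem:compare} and \eqref{eq:qR} give
\[
Z^k\cL_f(Z^{-k}u)\le\min\big(u-1+C\delta+Cq^\alpha,\ C\delta/q\big).
\]
Use the first bound where $Cq^\alpha\le1/4$ and the second elsewhere. For small
$\delta$, the right side is at most $u-1/2$. So $\cL_f$ is a contraction for the
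equivalent norm $\sup Z^k|h|/u$.

The equation $g=h+\cB(f,g)$ is equivalent to $(g-h)(0)=0$ and
\[
(\partial_t+v\cdot\nabla_x+\nu_f)(g-h)=Q^+(f,g-h)+Q^+(f,h)-h\nu_f .
\]
This has the form $(1-\cL_f)(g-h)=r$ with $\|r\|\lesssim\|h\|$, which proves the
bound on $\cG_f$. Finally,
$\cG_fS_tf_0=\sum_n\cL_f^n(e^{-\int\nu_f}S_tf_0)\ge0$.
\end{proof}

For $f$ as above and $\tilde f\in\cY([0,t_1])$, let
$\cW h=\cG_f\cB(h,\tilde f)$. Since $\cW h=\cB(f,\cW h)+\cB(h,\tilde f)$,
estimate \eqref{eq:bilinear} gives
\begin{equation}\label{eq:W}
\|\cW h\|\lesssim\|\tilde f\|\,\|h\|_*,\qquad
\|\cW h\|_*\lesssim t_1\|\tilde f\|\,\|h\|_* .
\end{equation}
So $\|\cW^2\|<1$ for small $t_1$, and the operator
\begin{equation}\label{eq:linearized}
h\mapsto h-\cB(f,h)-\cB(h,\tilde f)
\end{equation}
is invertible on $\cY([0,t_1])$. The same is true for any $t_1$, provided that
$0\le f\in\cY([0,t_1])$ is subcritical at all times. Indeed, the curve
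$\rho_f(t)$ is compact in $E$, so the interval splits into finitely many pieces
to which the short-time argument applies.

\subsection{Proof of Theorem \ref{thm:local}}\mbox{}

\smallskip
\noindent\textbf{Existence.} Let $f^0=S_tf_0$ and $f^{n+1}=\cG_{f^n}f^0$. We
apply Proposition \ref{prop:linear} with $\rho_0=\rho_{f_0}$. For small $t_1$,
induction and \eqref{eq:bilinear} give
\[
f^n\ge0,\qquad\|f^n\|\lesssim1,\qquad\|f^n-f^0\|_*\lesssim t_1 .
\]
The last bound keeps $\rho_{f^n}$ close to $\rho_0$ in $E$, as the next step
requires. Since $f^{n+1}-f^n=\cG_{f^n}\cB(f^n-f^{n-1},f^n)$, estimate
\eqref{eq:W} shows that $f^n$ converges, first for $\|\cdot\|_*$ and then for
$\|\cdot\|$. The limit is a non-negative solution, and it is subcritical for a
short time.

\smallskip
\noindent\textbf{Uniqueness and continuation.} If $\tilde f$ is another
solution, then $\tilde f-f$ lies in the kernel of \eqref{eq:linearized}, so it
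vanishes. Let $[0,T)$ be the maximal interval on which $f$ exists and is
non-negative and subcritical. If $T<\infty$ and $f$ is bounded in $Y_k$,
Duhamel's formula extends $f$ to $\cY([0,T])$. By maximality,
$\lambda(\rho_f(T))=1$.

\smallskip
\noindent\textbf{Dependence on the data and regularity.} The derivative of
$f\mapsto f-\cB(f,f)$ is \eqref{eq:linearized} with $\tilde f=f$. The implicit
function theorem gives an analytic solution map $\Phi$ near $f_0$, with values
in $\cY([0,t_1])$. For non-negative data it agrees with the solution
constructed above, by uniqueness and the continuation criterion. By Galilean
invariance and uniqueness,
\begin{equation}\label{eq:galilean}
\Phi\big(f_0(\cdot+y,\cdot+w)\big)(t,x,v)=f(t,x+y+tw,v+w)
\end{equation}
for small $y,w$. If $f_0\in Y_k^\infty$, the left side is a smooth function of
$(y,w)$ with values in $\cY([0,t_1])$. This proves (i).

\smallskip
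\noindent\textbf{Non-existence.} Suppose that $f\ge0$ is a solution and that
$\inf Z^kf_0>0$. Let $u(x,\omega)$ be the lower limit of $r^kf(t,x',r\omega')$ as
$(x',\omega')\to(x,\omega)$, $t\to0$ and $rt\to\infty$. It is bounded and lower
semicontinuous. We have
\[
f=e^{-\int\nu_f}S_tf_0+\cL_ff\ge cZ^{-k}+\cL_ff
\]
for some $c>0$. In $\cL_ff(t,x',r\omega')$, put $s=r(t-t')$. For fixed $s$ we
have $t'\to0$ and $rt'\to\infty$. At the corresponding point of the
characteristic, $\nu_f/r\to\rho_{f_0}(x-s\omega)$. Also, by
\eqref{eq:carleman}, \eqref{eq:plane} and Fatou's lemma,
\[
\liminf r^{k-1}Q^+(f,f)\ge(\rho_{f_0}\cK u)(x-s\omega,\omega).
\]
Fatou's lemma in $s$ now gives $u\ge c+Pu$, where $P=P_{\rho_{f_0}}$. Hence
$u\ge c$ and $Pu\le(1-c/\sup u)\,u$. So $\|P^n\|=\|P^n1\|_{L^\infty}$ decays
geometrically, and $\lambda(\rho_{f_0})<1$. This proves (ii). \qed

\section{Blow-up at criticality}\label{sec:blowup}

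From now on $5<k<6$, $K_c<K<2K_c$, and constants may depend on $K$. The density
of $M$ is $\rho_M(t)=Ka^{-3}G(\cdot/a)$, where $a^2=1+(1-t)^2$. Hence
$\lambda(\rho_M(t))=\ell(K/a^2)$. By Proposition \ref{prop:Kc}, $M$ is
subcritical before the time
\[
T_0=1-\sqrt{K/K_c-1}\in(0,1).
\]
For $\rho_c=\rho_M(T_0)$ we have
\begin{equation}\label{eq:transversal}
\lambda(\rho_c)=1,\qquad\int W_{\rho_c}\,\partial_t\rho_M(T_0)\,dx>0 .
\end{equation}
We take $t_0=T_0-\delta_0$ as the initial time in $\cL=\cL_f$. The small number
$\delta_0$ will depend only on $k$ and $K$.

\subsection{The resolvent estimate}\label{sub:resolvent}
Let $0\le f\in\cY([t_0,t_1])$ with $t_1\le1$. Write $\rho=\rho_f$ and
$\tau(t)=1-\lambda(\rho(t))$. In this subsection we assume
\begin{equation}\label{eq:medium}
\begin{gathered}
\|f\|_*\lesssim1,\qquad\|\rho(t)-\rho_c\|_E\le\delta_1,\qquad
\|\rho(t)-\rho(t')\|_E\lesssim|t-t'|^\alpha,\\
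\tau>0,\qquad-\tau'\approx1,
\end{gathered}
\end{equation}
where $\delta_1$ is small, depending only on $k$, $K$ and the bound on
$\|f\|_*$.

We need two functions besides $\varphi_\rho$. The first is
\[
\psi_\rho=\varphi_\rho+(1-\lambda(\rho))\sum_{n\ge0}P_\rho^n(1-\varphi_\rho).
\]
The function $1-\varphi_\rho$ has no component in the principal eigenspace. So
$\psi_\rho$ is bounded and Lipschitz in $\rho$ near $\rho_c$. For
$\psi=\psi_{\rho(t)}$ we have
\[
P_\rho\psi=\psi-\tau,\qquad\psi=\tau\sum_{n\ge0}P_\rho^n1\ge\tau .
\]
The second function will absorb the errors of Lemma \ref{lem:compare}. Since
$\lambda_{k+\alpha}(\rho_c)<1$ by Lemma \ref{lem:KR}, we may define
\[
\Xi=\sum_{n\ge0}P_{k+\alpha,\rho_c}^nX^\alpha .
\]
Then $X^\alpha\le\Xi\lesssim X^\alpha$ and
$P_{k+\alpha,\rho_c}\Xi=\Xi-X^\alpha$. Apply Lemma \ref{lem:compare} with
$\bar\rho=\rho_c$. Its error $C(\delta_1+q^\alpha)$ is at most $X^\alpha/2$ if
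$\delta_1$ is small and $Z$ is large. Hence, for some $Z_0$,
\begin{equation}\label{eq:corrector}
Z^k\cL(Z^{-k-\alpha}\Xi)\le Z^{-\alpha}\Xi-\tfrac12q^\alpha
\qquad\text{if }Z\ge Z_0 .
\end{equation}

\begin{proposition}\label{prop:resolvent}
Assume \eqref{eq:medium}. Let $i\in\{0,1\}$ and $A\ge0$. If $h\ge0$ is a Borel
function such that $Z^kh$ is bounded and
\[
h\le AZ^{-k}(\tau+q)^{-i}+\cL h\qquad\text{on }[t_0,t_1],
\]
then $h\lesssim AZ^{-k}(\tau+q)^{-i-1}$ on $[t_0,t_1]$.
\end{proposition}

\begin{proof}
\textbf{A barrier.} Let
\[
B=e^{\Lambda(t-t_0)}\big(Z^{-k}\psi+C_1Z^{-k-\alpha}\Xi\big).
\]
We claim that, for suitable constants $C_1$ and $\Lambda$,
\begin{equation}\label{eq:barrier}
\tau Z^{-k}\le B\lesssim Z^{-k},\qquad\cL B\le B-\tau Z^{-k}.
\end{equation}
The first two bounds are clear. Lemma \ref{lem:compare} with
$\bar\rho=\rho(t)$ and $\delta=0$ gives
\[
Z^k\cL(Z^{-k}\psi)\le\psi-\tau+Cq^\alpha .
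\]
Take $C_1=2C$. By \eqref{eq:corrector}, the last bound in \eqref{eq:barrier}
then holds for $Z\ge Z_0$ and any $\Lambda\ge0$. For $Z\le Z_0$, the weight $R$
is bounded along the characteristic, so
$\cL B\lesssim\Lambda^{-1}e^{\Lambda(t-t_0)}$. On the other hand
$B-\tau Z^{-k}\gtrsim e^{\Lambda(t-t_0)}$ there. A large $\Lambda$ completes the
proof of \eqref{eq:barrier}.

Fix $t$, and let $m<\infty$ be the supremum of $h/B$ over times up to $t$. Since
$\tau$ decreases, on $[t_0,t]$ we have
\[
h\le mB-\big(m\tau(t)-A\tau(t)^{-i}\big)Z^{-k}.
\]
The bracket cannot be positive, by the definition of $m$ and the bound
$B\lesssim Z^{-k}$. Therefore
\begin{equation}\label{eq:rough}
h(t)\lesssim A\,\tau(t)^{-i-1}Z^{-k}.
\end{equation}

\smallskip
\noindent\textbf{Slow particles.} Let $D=\tau+\mu q$. By \eqref{eq:char}, for
small $\mu>0$ we have
\begin{equation}\label{eq:Dmonotone}
(\partial_t+v\cdot\nabla_x)D\le-c,
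\end{equation}
with $c>0$ independent of $\mu$. Let $m'=\sup Z^kD^{i+1}h<\infty$. We split the
time integral in $\cL h(t)$ in two parts, with constants independent of $\mu$.

Where $\tau\ge\mu q$, we have $\tau\ge D(t)/2$. By \eqref{eq:rough} and
\eqref{eq:char}, this part is $\lesssim AZ^{-k}D(t)^{-i-1}$. Where $\tau<\mu q$,
we have $R\le1/q\le2\mu/D$. By \eqref{eq:Dbound} and \eqref{eq:Dmonotone}, this
part is
\[
\lesssim\mu m'Z^{-k}\int_{t_0}^tD^{-i-2}\,dt'\lesssim\mu m'Z^{-k}D(t)^{-i-1}.
\]
Thus $m'\le CA+C\mu m'$. Fixing $\mu$ small gives the result.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Let $0\le f_0\in Y_k^\infty$ satisfy \eqref{eq:small} with $\eps$ small. Then
$|T-T_0|\lesssim\eps$ and \eqref{eq:upper} holds. Moreover \eqref{eq:medium} and
the bound $\rho+|\nabla\rho|\lesssim X^{3-k}$ hold uniformly on $[t_0,T)$.
\end{proposition}

\begin{proof}
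Let $g=f-M$. Apply Theorem \ref{thm:local} to $M$ on $[0,t_0]$. By
\eqref{eq:galilean}, $\nabla_xf=\Phi'(f_0)\nabla_xf_0$. Since $\Phi$ is analytic,
we obtain $T>t_0$ and
\begin{equation}\label{eq:early}
\|g\|+\|\nabla_xg\|\lesssim\eps\qquad\text{on }[0,t_0].
\end{equation}
For $t_0\le t<T_1:=\min(T,T_0+\delta_0)$, set
\[
n(t)=\sup_{x,v}Z^k\Big(q|g|+q^{1+\alpha}(\tau+q)^{1-\alpha}|\nabla_xg|\Big).
\]
By \eqref{eq:char} and Lemma \ref{lem:bounds}, the expression under the
supremum is Lipschitz along characteristics, uniformly on compact time
intervals. So $n$ is continuous. We assume $n\le\sqrt\eps$ on $[t_0,t_1]$ and
show that $n\lesssim\eps$ there.

\smallskip
\noindent\textbf{Control of the medium.} We have $\|g(t)\|_*\le n$ and
\begin{equation}\label{eq:gradg}
|\nabla_xg|\le nZ^{-k}\min\big(q^{-2},\ \tau^{\alpha-1}q^{-1-\alpha}\big).
\end{equation}
Lemma \ref{lem:bounds} and the continuity equation
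$\partial_t\rho=-\operatorname{div}j_f$ give
\begin{gather*}
|\rho_g|+|\nabla\rho_g|\lesssim nX^{3-k},\qquad|j_g|\lesssim nX^{4-k},\\
|\partial_t\rho|\lesssim\tau^{\alpha-1}X^{4-k}.
\end{gather*}
In particular $\|\rho-\rho_c\|_E\lesssim\delta_0+\sqrt\eps$, and $\rho$ is a $C^1$
curve in $E$. By Lemma \ref{lem:variation} and an integration by parts,
\[
-\tau'=\int W_\rho\,\partial_t\rho_M\,dx+\int\nabla W_\rho\cdot j_g\,dx .
\]
The second integral is $O(\sqrt\eps)$. The first tends to the positive number
in \eqref{eq:transversal} as $\delta_0,\eps\to0$, by dominated convergence. We
fix $\delta_0$ so small that, for small $\eps$, we have $-\tau'\approx1$ and
$\|\rho-\rho_c\|_E\le\delta_1$. It follows that
$\int_{t'}^t\tau^{\alpha-1}\lesssim(t-t')^\alpha$, and all of
\eqref{eq:medium} holds.

\smallskip
\noindent\textbf{Estimate for $g$.} We have
\[
(\partial_t+v\cdot\nabla_x+\nu_f)g=Q^+(f,g)+F,\qquad F=Q^+(g,M)-M\nu_g .
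\]
Since $M+|\nabla_xM|\lesssim Z^{-k-1}$ and $R\le Z$, Lemma \ref{lem:bounds} and
\eqref{eq:gradg} give
\[
|F|+|\nabla_xF|\lesssim n\tau^{\alpha-1}Z^{-k}.
\]
Let $A(t)=\eps+\int_{t_0}^t\tau^{\alpha-1}n\,dt'$. Duhamel's formula,
\eqref{eq:early} and Proposition \ref{prop:resolvent} with $i=0$ yield
\begin{equation}\label{eq:g}
|g|\lesssim A(t)Z^{-k}(\tau+q)^{-1}.
\end{equation}

\smallskip
\noindent\textbf{Estimate for $\nabla_xg$.} A spatial derivative $\partial g$
solves the same linear equation, with the source
$Q^+(\partial f,g)-g\nu_{\partial f}+\partial F$. By \eqref{eq:gradg},
\[
|\nu_{\partial f}|\le|v|\int|\partial f|\,dv_1+\int|v_1||\partial f|\,dv_1
\lesssim R+\tau^{\alpha-1}.
\]
Together with \eqref{eq:Dbound} and \eqref{eq:g}, this gives
\[
|Q^+(\partial f,g)|+|g\nu_{\partial f}|
\lesssim A(t)\,(R+\tau^{\alpha-1})\,Z^{-k}(\tau+q)^{-1}.
\]
The integral of $R+\tau^{\alpha-1}$ along a characteristic is bounded. By
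\eqref{eq:Dmonotone}, the factor $(\tau+q)^{-1}$ is at most a constant times its
final value. So Proposition \ref{prop:resolvent} applies with $i=1$, and
\begin{equation}\label{eq:dg}
|\nabla_xg|\lesssim A(t)Z^{-k}(\tau+q)^{-2}.
\end{equation}

\smallskip
\noindent\textbf{Conclusion.} By \eqref{eq:g} and \eqref{eq:dg}, $n\lesssim A$.
Gronwall's lemma gives $n\lesssim A\lesssim\eps$. By continuity this holds on all
of $[t_0,T_1)$. There $|\lambda(\rho)-\lambda(\rho_M)|\lesssim\eps$ and
$\lambda(\rho)<1$, so \eqref{eq:transversal} forces $T_1\le T_0+C\eps$. Hence
$T_1=T$.

If $\tau$ had a positive limit at $T$, then $f$ would be bounded in $Y_k$ by
\eqref{eq:g}. This contradicts Theorem \ref{thm:local}(i). So $\tau\to0$, which
gives $\tau\approx T-t$ and $|T-T_0|\lesssim\eps$. Now \eqref{eq:upper} follows
from \eqref{eq:early} and \eqref{eq:g}.
\end{proof}

\subsection{The lower bound}
Let $f$ be as in Proposition \ref{prop:upper}. Since $\|f\|_*\lesssim1$, the
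integral of $\nu_f$ along any characteristic is bounded on $[0,T)$. Duhamel's
formula therefore gives $f\gtrsim S_tf_0$ and
\begin{equation}\label{eq:super}
f\ge c\,S_tf_0+\cL f\qquad\text{on }[t_0,T).
\end{equation}

\begin{proposition}\label{prop:lower}
There is a constant $C_3$ such that the following holds for $t_1<T$ close to
$T$. Let $\tau_1=\tau(t_1)$, $\tau_1\le\theta\le\alpha$ and $\eps_1>0$. Suppose
that $S_tf_0\ge\eps_1Z^{-k}$ on the set
\[
\Omega=\big\{t_1-\tau_1\le t\le t_1,\quad X\le\tau_1Z\le e^{1/\theta},\quad
|x\times v|\le|v|^{5/4}\big\}.
\]
Then
\[
f(t_1,x,v)\gtrsim\eps_1\theta^{-1}|v|^{-k}
\]
whenever $C_3X\le\tau_1Z\le e^{1/(2\theta)}$ and the half-line
$\{x-sv:s\ge0\}$ meets the unit ball.
\end{proposition}

\begin{proof}
Let $V=e^{1/\theta}/\tau_1$, $\eta(t)=\big((t-t_1+\tau_1)_+/\tau_1\big)^\alpha$
and $\varphi=\varphi_{\rho(t)}$. On $[t_0,t_1]$ define
\[
H=Z^{-k}\Big[\big(1-(Z/V)^\theta\big)\,\eta\varphi
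-C_2(\tau_1Z)^{-\alpha}\Xi\Big],\qquad C_2\ge\sup\varphi .
\]
If $H>0$, then $t>t_1-\tau_1$, $Z<V$ and $\varphi>C_2(q/\tau_1)^\alpha$. The last
inequality gives $q<\tau_1$, so $|v|\approx Z\ge Z_0$ for small $\tau_1$. By Lemma
\ref{lem:variation} it also gives $|x\times\widehat v|\lesssim(\tau_1Z)^\alpha$.
Since $\alpha\le1/4$, we conclude that $\{H>0\}\subset\Omega$ for small $\tau_1$.

The function $\eta\varphi$ vanishes at $t_0$. We apply Lemma \ref{lem:compare}
to it with $\bar\rho=\rho(t)$, $\delta=0$ and $L\approx\tau_1^{-\alpha}$, once for
$\kappa=k$ and once for $\kappa=k-\theta$. Since $P_\rho\varphi=(1-\tau)\varphi$ and
$\|P_{k-\theta,\rho}-P_{k,\rho}\|\lesssim\theta$, we get
\begin{align*}
Z^k\cL(Z^{-k}\eta\varphi)&\ge(1-\tau)\,\eta\varphi-C(q/\tau_1)^\alpha,\\
Z^{k-\theta}\cL(Z^{\theta-k}\eta\varphi)&\le\eta\varphi+C\theta
+C(q/\tau_1)^\alpha .
\end{align*}
On $\{H>0\}$ we have $Z<V$ and $\tau\lesssim\tau_1\le\theta$. If $C_2\ge4C$, the
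terms $C(q/\tau_1)^\alpha$ are absorbed by \eqref{eq:corrector}. Therefore
\[
H\le C\theta Z^{-k}+\cL H\qquad\text{on }\{H>0\}.
\]
Let $h=(c_1\eps_1\theta^{-1}H-f)_+$, with $c_1>0$ small. The last inequality,
\eqref{eq:super} and the hypothesis show that $h\le\cL h$ wherever $h>0$, and
hence everywhere. Proposition \ref{prop:resolvent} with $A=0$ gives $h=0$, that
is, $f\ge c_1\eps_1\theta^{-1}H$.

On $\{|x|\le2\}$, both $\rho$ and $\varphi$ are bounded below, since $\rho$ is
close to $\rho_c$. So $\varphi=\lambda^{-1}\cT_\rho\cK\varphi\gtrsim1$ whenever the
backward half-line meets the unit ball. At the points in the statement we have
$\eta=1$, $(Z/V)^\theta\le e^{-1/2}$ and
$(\tau_1Z)^{-\alpha}\Xi\lesssim C_3^{-\alpha}$. Thus $H\gtrsim Z^{-k}$ there, if
$C_3$ is large.
\end{proof}

For fixed $x$, the directions $\widehat v$ allowed in Proposition
\ref{prop:lower} form a set of measure $\gtrsim X^{-2}$.

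\subsection{Proof of Theorem \ref{thm:main}}
The first part is Proposition \ref{prop:upper}. The upper bounds in
\eqref{eq:rates} follow from \eqref{eq:upper}, because
\[
\int_{\R^3}\frac{|v|^2Z^{-k}}{\tau+q}\,dv\le X^{5-k}
\int_{\R^3}\frac{\la w\ra^{2-k}}{\tau+\la w\ra^{-1}}\,dw\lesssim\tau^{k-6}.
\]
Now assume \eqref{eq:tail}. Since $x\times v$ is constant along characteristics,
Proposition \ref{prop:lower} applies with $\eps_1\approx\eps_0$ and
$\theta=\tau_1$. Let $x$ range over a compact set and let $t_1$ be close to $T$.
In the allowed directions we obtain
\[
f(t_1,x,v)\gtrsim\eps_0\tau_1^{-1}|v|^{-k}\qquad\text{for }
C_3X\le\tau_1|v|\le2C_3X .
\]
This is the lower bound on the weighted norm. It also gives
\[
e_f(t_1,x)\gtrsim\eps_0\tau_1^{-1}X^{-2}(X/\tau_1)^{5-k}
=\eps_0X^{3-k}\tau_1^{k-6}.
\]
Since $\tau_1\approx T-t_1$, the proof is complete. \qed

\subsection{Proof of Theorem \ref{thm:finite}}
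We keep only the fast particles that cross the cloud near a given time
$b\in[0,1]$. Let $a=\frac1p+\frac12$ and
\[
f_0^b=M(0)+\frac{\eps Z^{-k}}{\big(\log(2+|v|^2)\big)^a}
\exp\Big(-\frac{|x+bv|^2}{\la v\ra^{2\alpha}}\Big).
\]
This function is positive, lies in $Y_k^\infty$, and satisfies \eqref{eq:small}
with $C\eps$ in place of $\eps$. We have
\[
\int Z^2f_0^b\,dx\,dv\lesssim1+\int\la v\ra^{2-k+3\alpha}\,dv<\infty .
\]
As $f_0^b$ is bounded, $\int f_0^b|\log f_0^b|$ is finite too. Also
$\la v\ra^m\sup_xf_0^b\in L^p_v$, because $a>1/p$. Fix $\eps$ small. Let $f^b$ be
the solution, and let $T(b)\in(0,1)$ be the time given by Proposition
\ref{prop:upper}.

\smallskip
\noindent\textbf{Choice of $b$.} We claim that $T(b)$ is continuous. Fix $b$ and
$t\in(t_0,T(b))$. By Lemma \ref{lem:KR}, there is $k'\in(5,k)$ such that
$\lambda_{k'}(\rho_{f^b})<1$ on $[0,t]$. The map $b'\mapsto f_0^{b'}$ is
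continuous into $Y_{k'}$. Apply Theorem \ref{thm:local} with the exponent $k'$.
For $b'$ near $b$, it gives solutions on $[0,t]$ that converge to $f^b$ as
$b'\to b$. By uniqueness they agree with $f^{b'}$ before the time $T(b')$.

By Lemma \ref{lem:KR} and the comment after it, the values of $\lambda_k$ along
these solutions converge uniformly on $[0,t]$. In particular they stay away
from $1$. By \eqref{eq:upper}, we conclude that $T(b')>t$ for $b'$ near $b$, and
that
\[
\limsup_{b'\to b}\,(T(b')-t)\lesssim1-\lambda_k(\rho_{f^b}(t))\lesssim T(b)-t .
\]
Letting $t\to T(b)$ proves the claim. By the intermediate value theorem, there
is $b$ with $T(b)=b$. We fix this $b$ and write $f=f^b$ and $T=b$.

\smallskip
\noindent\textbf{Growth of the norm.} Apply Proposition \ref{prop:lower} with
$\theta$ defined by $e^{1/\theta}=\tau_1^{-\alpha}$. Then
$\theta^{-1}\approx|\log\tau_1|$. On $\Omega$ we have $|v|\approx Z\ge1/\tau_1$,
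and so
\[
|(x-tv)+bv|=|x+(T-t)v|\lesssim\tau_1Z\le\tau_1^{-\alpha}\lesssim\la v\ra^\alpha .
\]
Moreover $\log(2+|v|^2)\lesssim|\log\tau_1|$ on $\Omega$. The hypothesis of the
proposition thus holds with $\eps_1\approx\eps|\log\tau_1|^{-a}$. In the allowed
directions we obtain
\[
\la v\ra^mf(t_1,x,v)\gtrsim\eps|\log\tau_1|^{1-a}|v|^{-3/p}
\qquad\text{for }C_3X\le\tau_1Z\le\tau_1^{-\alpha/2}.
\]
For fixed $x$ and $t_1$ close to $T$, this range contains $\gtrsim|\log\tau_1|$
dyadic shells of velocities. Hence
\[
\|\la v\ra^mf(t_1,x,\cdot)\|_{L^p_v}
\gtrsim\eps X^{-2/p}|\log\tau_1|^{1-a+1/p}
=\eps X^{-2/p}|\log\tau_1|^{1/2}.
\]
Since $\tau_1\approx T-t_1$, the theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{AL} I. Ampatzoglou and T. L\'eger, \emph{Moment-preserving Young's
inequality for the hard potential Boltzmann gain operator}, arXiv:2505.09554.

\bibitem{ACI} H. Andr\'easson, S. Calogero and R. Illner, \emph{On blowup for
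gain-term-only classical and relativistic Boltzmann equations}, Math. Methods
Appl. Sci. 27 (2004).

\bibitem{Ar} L. Arkeryd, \emph{$L^\infty$ estimates for the space-homogeneous
Boltzmann equation}, J. Stat. Phys. 31 (1983).

\bibitem{BGGL} C. Bardos, I. M. Gamba, F. Golse and C. D. Levermore,
\emph{Global solutions of the Boltzmann equation over $\R^D$ near global
Maxwellians with small mass}, Comm. Math. Phys. 346 (2016).

\bibitem{BCG} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol and
J. Yang, \emph{Finite time singularities in the Landau equation with very hard
potentials}, arXiv:2602.05981.

\bibitem{BG} M. Briant and Y. Guo, \emph{Asymptotic stability of the Boltzmann
equation with Maxwell boundary conditions}, J. Differential Equations 261
(2016).

\bibitem{Cao} C. Cao, \emph{Cutoff Boltzmann equation with polynomial
perturbation near Maxwellian}, J. Funct. Anal. 283 (2022).

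\bibitem{Car} T. Carleman, \emph{Probl\`emes math\'ematiques dans la th\'eorie
cin\'etique des gaz}, Almqvist \& Wiksell, 1957.

\bibitem{CZ} K. M. Case and P. F. Zweifel, \emph{Linear Transport Theory},
Addison-Wesley, 1967.

\bibitem{CGSZ} X. Chen, Y. Guo, S. Shen and Z. Zhang, \emph{Sharp $H^s_x$
ill-posedness of the hard-sphere Boltzmann equation}, arXiv:2606.01331.

\bibitem{Cor} N. R. Corngold, \emph{Time-dependent collision cascades}, Phys.
Rev. A 39 (1989).

\bibitem{dP} B. de Pagter, \emph{Irreducible compact operators}, Math. Z. 192
(1986).

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for
Boltzmann equations: global existence and weak stability}, Ann. of Math. 130
(1989).

\bibitem{NC} \emph{Finite-time singularities in the non-cutoff Boltzmann
equation with very hard potentials}, arXiv:2612.22151.

\bibitem{GHS} W. Golding, C. Henderson and L. Silvestre, \emph{Pointwise bounds
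and obstructions to blowup for the Landau and Boltzmann equations},
arXiv:2605.20426.

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, \emph{Factorization of
non-symmetric operators and exponential $H$-theorem}, M\'em. Soc. Math. Fr. 153
(2017).

\bibitem{IS} R. Illner and M. Shinbrot, \emph{The Boltzmann equation: global
existence for a rare gas in an infinite vacuum}, Comm. Math. Phys. 95 (1984).

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang and K. Zhou, \emph{On
blow-up for the cut-off Boltzmann equation with very hard potentials},
arXiv:2611.02970.

\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators},
Springer, 1966.

\bibitem{LW} X. Lu and B. Wennberg, \emph{Solutions with increasing energy for
the spatially homogeneous Boltzmann equation}, Nonlinear Anal. Real World Appl.
3 (2002).

\bibitem{MK} M. Mokhtar-Kharroubi, \emph{Mathematical Topics in Neutron
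Transport Theory}, World Scientific, 1997.

\bibitem{OAI} OpenAI, \emph{Nonuniqueness with local conservation for the
hard-sphere Boltzmann equation}, preprint, github.com/openai/math, 2026.

\bibitem{Sch} H. H. Schaefer, \emph{Banach Lattices and Positive Operators},
Springer, 1974.

\bibitem{Sig} P. Sigmund, \emph{Theory of sputtering. I}, Phys. Rev. 184 (1969).

\bibitem{Zhu} Y. Zhu, \emph{Unconditional pointwise bounds for the hard-sphere
Boltzmann equation in space dimension one}, arXiv:2612.02164.

\end{thebibliography}

\end{document}
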